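\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ancestry Labeling up to a Triple Logarithm,\\ with Shorter Labels for Almost All Nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal size of ancestry labels for $n$-node rooted trees up to a triple logarithm. It is
\[
\log_2 n+\varphi\log_2\log_2 n\pm O(\log\log\log n),\qquad \varphi=(1+\sqrt5)/2 .
\]
The scheme of Fraigniaud and Korman has coefficient $3$ in place of $\varphi$, and the best published upper and lower bounds have coefficients $2$ and $1$. It follows that a smallest universal poset for $n$-node forests has $n\log^{\varphi}n$ elements, up to a power of $\log\log n$.

We also show that very few nodes need labels this long. We give an interval containment scheme, with linear construction time and constant query time, in which for every $t\ge1$ at most a fraction $2^{-2^t}$ of the labels exceed $\log_2 n+\frac32\log_2\log_2 n+t+O(1)$ bits. Its average label size is thus below the worst-case label size of every scheme.
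\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

An \emph{ancestry-labeling scheme} gives each node of a rooted tree a bit string, so that the strings of $u$ and $v$ alone tell whether $u$ is an ancestor of $v$. Kannan, Naor and Rudich~\cite{KNR} obtained labels of $2\log n$ bits from DFS intervals.\footnote{Logarithms are in base 2, except for $\ln$.} Such labels fill the in-memory indexes of XML search engines, and much work has gone into shortening them.

Fraigniaud and Korman~\cite{FK} reached $\log n+3\log\log n+O(\log\log\log n)$ bits, where the second term has the right order of magnitude. We ask for the best possible statement of this form, with the same error term. Since the size of an index is the sum of its label sizes, we also ask how many nodes need the longest labels.

\subsection{Related work}

\subsubsection{Labeling schemes}

Before~\cite{FK}, Abiteboul et al.~\cite{AAKMR} obtained $\log n+O(\sqrt{\log n})$ bits. The best published upper bound is $\log n+2\log\log n+O(1)$, due to Dahlgaard, Knudsen and Rotbart~\cite{DKR}; see~\cite{GJL} for a variant based on heavy paths. The best published lower bound is $\log n+\log\log n-O(1)$, due to Alstrup, Bille and Rauhe~\cite{ABR}.

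We use several earlier ideas. Heavy paths are from~\cite{ST}, and rounding intervals at a resolution that depends on their length is from~\cite{FK,DKR}. Our use of sets other than intervals was suggested by work of Kane and Tao~\cite{KT}, which shows that a family of sets can contain many more splits $A=B\sqcup C$ than a family of intervals of the same size. Forcing new labels at each scale is the idea of~\cite{ABR}. An induction on the probability that a random tree embeds in a set of labels is also used in Li's lower bound for routing~\cite{Li}.

\subsubsection{Universal posets}

Fraigniaud and Korman~\cite{FK} related ancestry labels to universal posets. They obtained a universal poset of size $O(n^k\log^{3k+o(k)}n)$ for the $n$-element posets of tree-dimension at most $k$. For $k=1$, the lower bound from~\cite{ABR} is $\Omega(n\log n)$.

\subsection{Our contributions}

Our main result is that the optimal label size is $\log n+\varphi\log\log n\pm O(\log\log\log n)$ (Theorems~\ref{th:upper} and~\ref{th:lower}). Thus the number of labels needed is known up to a factor $(\log\log n)^{O(1)}$. The lower bound holds for arbitrary decoders. The upper bound concerns label size only, and we do not claim the time bounds of~\cite{FK} for it.

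Our second scheme (Theorem~\ref{th:average}) keeps those time bounds, and matches the worst case of~\cite{DKR} up to an additive constant. Its average label size is $\log n+\frac32\log\log n+O(1)$, with a doubly exponential tail. Since $\frac32<\varphi$, average and worst-case label sizes have different second-order terms.

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:average} gives the simpler scheme, Section~\ref{sec:main} the main scheme, and Section~\ref{sec:lower} the lower bound. These three sections are independent, and each has its own local notation. Section~\ref{sec:posets} treats posets, and Section~\ref{sec:further} lists open questions.

\section{Preliminaries}\label{sec:prelim}

A scheme consists of a \emph{marker}, which labels the nodes of a forest, and a \emph{decoder}, which knows $n$ and answers a query from two labels. Every node is its own ancestor, so the labels within a forest are distinct. Time bounds refer to a RAM with $\Theta(\log n)$-bit words.

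Throughout, $n$ is large, and
\[
L=\log n,\qquad \ell=\lceil\log L\rceil,\qquad \gamma=\varphi-1=0.618\ldots
\]
We use the identities $\gamma\varphi=1$ and $\gamma+\gamma^2=1$. The \emph{size} $|J|$ of a subtree $J$ is its number of nodes, and $|u|$ is the size of the subtree rooted at $u$. The \emph{heavy path} from $u$ repeatedly moves to a child of largest size.

\section{Short labels for almost all nodes}\label{sec:average}

\subsection{Informal description}

Rounding intervals up by a factor $1+\epsilon$ wastes an $\epsilon$ fraction of the space at each of $L$ scales, which forces $\epsilon\approx1/L$. We instead round the boundary between two intervals, so that one gains what the other loses. The space available per node is then a martingale, and $\epsilon\approx1/\sqrt L$ suffices for most nodes.

\subsection{The scheme}

A \emph{group} is a set of $m$ nodes, forming one subtree or several sibling subtrees, together with a real interval $[x,y)$. Its \emph{density} is $\rho=(y-x)/m$. We start with the whole forest and $[0,Cn)$, where $Cn$ is a power of two and $C=\Theta(1)$ is large.

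Each group is in a \emph{phase} $t\in\{0,\dots,t^*\}$, where $t^*=\lceil\ell/2\rceil$, and uses the precision $\epsilon=2^{-t-t^*-7}$. The initial phase is $0$. A group with $m\ge2$ is split in two. Its first part is its root if it is a tree, and otherwise any of its trees of size at most $m/2$. Let $w$ be the size of this part, and let $2^h$ be the largest power of two not exceeding $\epsilon\rho w$. Cut $[x,y)$ at the point $x+\rho w$ rounded down to a multiple of $2^h$, and give the left piece to the first part.

Both parts inherit the phase. A part moves from phase $t<t^*$ to phase $t+1$ if its density has fallen below $1-2^{-\lceil t/2\rceil-1}$ times the density at the start of phase $t$. A node whose subtree receives $[x,y)$ is assigned the integer interval $[x,y)\cap\mathbb Z$.

\begin{theorem}\label{th:average}
There is an ancestry-labeling scheme for $n$-node forests whose decoder tests interval containment in constant time, whose marker runs in linear time, and which has the following properties.
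\begin{enumerate}
\item Every label has at most $\log n+2\log\log n+O(1)$ bits.
\item For every $t\ge1$, at most $n2^{-2^t}$ labels have more than $\log n+\frac32\log\log n+t+O(1)$ bits.
\end{enumerate}
In particular, the average label size is at most $\log n+\frac32\log\log n+O(1)$.
\end{theorem}

\begin{proof}
Follow a uniformly random node through the groups containing it. Each split multiplies the density by some $1+\xi$. Here $|\xi|\le\epsilon$ if the node is in the first part, and $|\xi|\le\epsilon w/(m-w)$ otherwise. Since length is conserved, $\xi$ has conditional mean $0$ and conditional variance at most $2\epsilon^2w/m$.

The node is in the first part at most $L$ times, and $\sum w/m\le L$. So within one phase we always have $\sum|\xi|\le3\epsilon L$ and $\sum\xi^2\le3\epsilon^2L$, and the variances sum to at most $2\epsilon^2L$. In particular the last phase loses only a constant factor in density. By the rule for ending phases, so do all the others together. For large $C$ all densities are therefore at least $1$. Each singleton group then contains an integer, and ancestry is equivalent to containment.

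If phase $t$ ends, then $\ln(1+\xi)\ge\xi-\xi^2$ gives $\sum\xi\le-2^{-t/2}/4$ over that phase. Put $\lambda=10\cdot2^{3t/2}$. As $\lambda\epsilon\le1$, we have $\mathbb E\,e^{-\lambda\xi}\le e^{\lambda^2\operatorname{Var}\xi}$ at each split. So phase $t$ ends with probability at most
\[
\exp\bigl(-\lambda2^{-t/2}/4+2\lambda^2\epsilon^2L\bigr)\le2^{-2^{t+1}}.
\]

Now let a node have the interval $[x,y)$. Unless $y=Cn$, the point $y$ was created as a multiple of some $2^h$, when a tree containing the node was split off in some phase $t$. Then $y-x\le2^{h+1}/\epsilon$. The label stores $\lceil x\rceil$, $h$ and $y/2^h-\lfloor\lceil x\rceil/2^h\rfloor$, in $L+\ell+t^*+t+O(1)$ bits. Both size bounds follow. All numbers have $O(L)$ bits, and there are $n-1$ splits.
\end{proof}

\section{The general ancestry-labeling scheme}\label{sec:main}

\subsection{Informal description}

We permute a padded DFS order, and label each node by a description of the set of addresses of its descendants. An interval with one free end costs one bit per bit of precision, and one with two free ends costs two. By exchanging small pieces, called \emph{tokens}, between neighboring subtrees, we replace the cost $2$ by $1.6$.

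Tokens have a drawback. If a light subtree is $2^d$ times smaller than the subtree it hangs from, then the path nodes next to it spend $\log d$ bits to name the scale of its tokens. We therefore use no tokens for its first $\varphi\log d$ bits of precision. Every extra cost is then at most $\gamma$ times the logarithm of the rarity of the event causing it. Padding removes all events much rarer than $1/L$, so the extra costs total about $\gamma\ell$. Naming the node's own scale takes another $\ell$ bits.

The tight case arises inside these small light subtrees. There we bring tokens back in stages, which keeps the total error at $O(\log\ell)$.

\paragraph{Parameters.}
Fix a small constant $\eps>0$, and then large integer constants $c$ and $g$. Let $Q\in[\ell^c,2\ell^c]$ be prime, and put $G=Q^g$ and $W=\ell^4$. Until the final bound, hidden constants do not depend on $\eps$, $c$ or $g$. \emph{Level} $j$ corresponds to the scale $Q^j$. \emph{Block} $b$ consists of the levels $gb,\dots,gb+g-1$. A set of $x$ levels \emph{spans} $x\log Q$ bits.

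\subsection{The decomposition}

By adding $O(n)$ nodes, we may assume that the forest is a tree in which each node has at most two children. List it in DFS order, initially with the lighter child first.

A \emph{leg} is the whole tree, or the subtree of a first child that has a sibling. The \emph{parent} of a leg $J$ is the smallest leg strictly containing it. This defines the \emph{siblings} and the \emph{depth} of $J$. Put $d_J=\log(|\text{parent of }J|/|J|)$. The whole tree has $d_J=0$, and its parent is understood to contain everything. Call $J$ \emph{remote} if $d_J\ge W$.

Each leg has a \emph{padding} $\pi(J)\le|J|$, defined below in terms of larger legs.

\paragraph{Stages.}
Process the remote legs in order of decreasing size. For a remote leg $J$, let $b_0\ge0$ be the least integer such that
\begin{equation}\label{eq:b0}
G^{b_0+3}>\max\{|J|/d_J^{\varphi},\ \pi(J)\}.
\end{equation}
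Put $b_{i+1}=b_i+1+\lfloor\eps(b_i-b_0)\rfloor$ and $T_i=G^{b_{i+1}+3}$. \emph{Stage} $i$ consists of the blocks $b_i,\dots,b_{i+1}-1$. Its \emph{cores} are disjoint subtrees, obtained by trimming each core of stage $i-1$, or $J$ itself if $i=0$.

To define trimming, put $T=T_i$, and call a node a \emph{fork} if it has two children of size at least $T$. To \emph{probe} a node $u$, do the following.
\begin{itemize}
\item If $|u|<10T$, stop.
\item Otherwise, if the heavy path from $u$ has a fork $f$ with $|u|-|f|<4T$, return the first one.
\item Otherwise, let $u'$ be the first node on that path with $|u|-|u'|\ge T$. Declare its subtree a \emph{shielded} core with \emph{source} $u'$, and stop.
\end{itemize}
To \emph{trim} a subtree, probe its root. If a fork is returned, start a \emph{left walk} at its lighter child and a \emph{right walk} at its heavier child. A walk probes its current node. Whenever a fork is returned, the heavier child's subtree is declared a core, and the walk continues at the lighter child. The right walk also reorders these two children, so that the lighter one comes last.

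Sizes halve along a walk, so the construction has the following properties.
\begin{itemize}
\item[\bf P1.] New cores have size at least $T_i$. Sources and unshielded cores are at least $T_i$ nodes away from both ends of the trimmed subtree.
\item[\bf P2.] Trimming creates $O(\ell)$ cores, and leaves out $O(\ell)$ intervals of at most $10T_i$ nodes each. There are $O(\eps^{-1}\log\ell)$ stages.
\item[\bf P3.] Only subtrees of size at least $|J|/L^2$ are reordered, so no new remote leg is created. In each stage, a node enters at most one leg that exceeds half of its parent. Hence a node lies in $O(x+\ell)$ legs whose sizes are within a factor $2^x$ of each other.
\end{itemize}
The two ends of any leg are its \emph{anchors of rank} $0$. The left ends of the intervals left out in stage $i$ are anchors of $J$ of rank $i+1$. A leg has at most $(O(\ell))^r$ anchors of rank $r\ge1$.

\paragraph{Padding.}
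Let $\dist$ be the distance in the DFS order. A leg $J$ is \emph{near} an anchor $e$ of a larger leg $J'$ if $J$ lies in the parent of $J'$, its depth exceeds that of $J'$ by at most $W$, and
\[
\Delta:=\min\Bigl\{L^2,\ \frac{|J'|}{|J|+\dist(J,e)}\Bigr\}\ge\frac13 .
\]
Summing over these pairs $(J',e)$, define
\[
\omega(J)=\min\Bigl\{L,\ 1+d_J+\sum\Delta\,\omega(J')\,\ell^{-6-2\,\mathrm{rank}(e)}\Bigr\},
\qquad \pi(J)=\Bigl\lceil\frac{|J|\,\omega(J)}{WL}\Bigr\rceil .
\]
Insert $\pi(J)$ dummy positions on both sides of both ends of each leg $J$. Add at least $n$ more at each end of the order, so that the resulting \emph{line} has length $N\in[Q^9n,Q^{10}n)$, a power of $Q$. From now on, ``length'' and ``distance'' refer to this line, while $|\cdot|$ and $\dist$ still count nodes.

\begin{lemma}\label{lem:pad}
Every leg $P$ has length $O(|P|)$.
\end{lemma}

\begin{proof}
Fix $(J',e)$. The legs near $e$ with $\Delta\in[2^x,2^{x+1})$ have total size $O(W2^{-x}|J'|)$, because legs of equal depth are disjoint. Hence $\sum_J|J|\Delta=O(\ell^5|J'|)$. After weighting and summing over its anchors, $J'$ contributes at most $|J'|\omega(J')/2$ to $\sum_J|J|\omega(J)$.

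Let $\Omega=\sum_{J\subseteq P}|J|\omega(J)$. Legs at most $W$ generations below $P$ contribute $O(WL|P|)$. Deeper legs are near only anchors of legs inside $P$. The terms $1+d_J$ contribute $O(L|P|)$, since the $d_J$ telescope along the legs containing a node. So $\Omega\le O(WL|P|)+\Omega/2$.
\end{proof}

A \emph{dip} of a node $v$ is a real interval $[\log D,\log|J|]$, where $J$ is a leg whose parent contains $v$, $\omega(J)<L$, and $D\ge\max\{\pi(J),\dist(v,e)\}$ for some anchor $e$ of $J$.

\begin{lemma}\label{lem:dips}
Consider $r$ dips of $v$ whose legs differ in depth by at most $W$, and whose anchors have total rank $i$. Suppose that each of these legs lies in the parent of every larger one. If the union of the dips has measure $\rho$, then for some largest leg $J$ among them,
\[
\rho+\log(1+d_J)\le\ell+O((r+i)\log\ell).
\]
\end{lemma}

\begin{proof}
Discard dips contained in others, and number the rest so that $|J_h|$ and $D_h$ increase. Put $\lambda_1=\log(|J_1|/D_1)$ and $\lambda_h=\log(|J_h|/\max\{|J_{h-1}|,D_h\})$. Then $\rho=\sum\lambda_h$. By the triangle inequality through $v$, the leg $J_{h-1}$ is near the anchor of $J_h$, with $\Delta\ge2^{\lambda_h}/3$. No $\omega(J_h)$ equals $L$, so
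\[
\log\omega(J_1)\ge\log(1+d_J)+\rho-\lambda_1-O((r+i)\log\ell).
\]
Finally, $D_1\ge\pi(J_1)$ gives $\lambda_1+\log\omega(J_1)\le\log(WL)$.
\end{proof}

\paragraph{Major intervals.}
Legs and cores are intervals of the line. A core that is not a leg ends where the smallest leg containing it ends. It starts at its source if it is shielded, and at the end of its lighter sibling otherwise.

In block $b$, a leg is \emph{major} if its size is at least $G^{b+3}$. This rule changes inside a remote leg $J$, and for $J$ itself, once $b\ge b_0$. There the major intervals are the cores of the current stage, and the legs of size at least $G^{b+3}$ inside them. We exclude the legs that start among the first $T_i$ nodes of a shielded core, and all legs inside those.

The \emph{cuts} are the ends of the major intervals, except the sources. They divide the line into \emph{gaps}. There is a gap of length zero where one major interval ends and another starts. The definitions give three more properties.
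\begin{itemize}
\item[\bf P4.] A cut of block $b$ is a cut in every earlier block, where it is an end of a major interval of size at least $G^{b+3}$. So gaps only merge as $b$ grows.
\item[\bf P5.] A gap that ends at the right end of a major interval has length at least $G^{b+3}$.
\item[\bf P6.] Every leg of size at least $L^3Q^j$ is major at level $j$.
\end{itemize}
For P4, note that the cuts of a new core are ends of the trimmed subtree or of legs at forks. For P5, note that the subtree following a leg is at least as large as that leg, or has size at least $T_i$ if the two were reordered in stage $i$.

\subsection{Tokens}

Let $m$ be the largest multiple of $2^{10}$ not exceeding $0.499\log Q$.

\begin{lemma}\label{lem:tokens}
There are $11m$ tokens, $m$ of each color $0,\dots,10$, with integer weights in $[Q,2Q)$, and a set $Y\subseteq[0,Q)$ of at most $\lceil Q^{0.005}\rceil$ integers, with the following property. Let $S$ be a set of between $2m(1-2^{-10})$ and $2m$ tokens, with an even number of each color. Then every residue modulo $Q$ equals $\mathrm{weight}(S')+y$, for some $y\in Y$ and some $S'\subseteq S$ containing half of each color.
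\end{lemma}

\begin{proof}
Choose the weights independently and uniformly, and put $r=4000$. An affine subspace of dimension $r$ over $\mathbb F_Q$ contains at most $2^r$ zero-one vectors. So if more than $2^r$ subsets of $S$ have the same weight modulo $Q$, then $r+2$ affinely independent ones do. This has probability at most $2^{2m(r+2)}Q^{-r-1}\le Q^{-7}$. There are at most $Q^6$ sets $S$, so we can fix weights for which it never happens.

Each $S$ has at least $2^{|S|}/(2m+1)^{11}$ admissible subsets. They give at least $Q^{0.996}$ residues. A random $Y$ fails for a given $S$ and a given target with probability at most $\exp(-Q^{0.001})$. A union bound completes the proof.
\end{proof}

\subsection{The marker algorithm}

A \emph{cell} of level $0$ is a position of the line. A cell of level $j+1$ is a sequence of $Q$ cells of level $j$. We form cells bottom-up until one remains, and give it address $0$. The members of a cell with address $a$ get the addresses $aQ,\dots,aQ+Q-1$.

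Let $I(v)$ be the interval from $v$ to the end of the smallest leg containing $v$, and let $A(v)$ be the set of addresses of its positions. However the cells are formed,
\begin{equation}\label{eq:contain}
v\text{ is an ancestor of }u\iff A(u)\subseteq A(v).
\end{equation}

Before step $j$, each cell of level $j$ is either in the \emph{list} of a gap or in the \emph{reservoir} of a major interval. Initially each gap lists its positions, and the reservoirs are empty.

\paragraph{Components.}
Suppose that a gap ends at the start of an unshielded major interval $M$. We call $M$ its \emph{junction}. Its left and right \emph{children} are the gaps that begin at the start and at the end of $M$. At level $j$, such a gap is a \emph{link} if it is shorter than $\ell^2Q^{j+1}$ and does not begin at the end of a shielded core. All other gaps are \emph{terminal}.

Every terminal gap $S$ with a junction defines a binary tree, called a \emph{component}. Its root is artificial. The left child of the root is a leaf, standing for the right end of $S$. The right child is an artificial empty link with the junction and the children of $S$. The tree continues through links down to terminal gaps, which are leaves and stand for their left ends. The ends represented by leaves, and the sources, are called \emph{taps}.

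The \emph{port} of a leaf is the leaf itself. The port of a link is the leaf reached by going left once and then always right; it lies inside the link's junction. The \emph{host} of an internal node is the largest junction among the links at most ten generations below it, including itself.

\paragraph{Step $j$.}
Cells are taken at a tap from the corresponding end of the list. At a source $s$ in a gap starting at $a$, they are taken at index $\lfloor(s-a)/Q^j\rfloor$.
\begin{enumerate}
\item For each shielded core, take a \emph{bundle} of between $\ell Q$ and $(\ell+1)Q$ cells at its source. Put it at the front of the list of the gap that follows the core.
\item Move the list of each link to the end of the reservoir of its junction.
\item Extend each reservoir to a multiple of $Q$ cells by a \emph{filler} of fewer than $Q$ cells. Take it at the source for a shielded core, and otherwise at the port of the link with this junction.
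\item Each internal node of a component appends a \emph{pool} to the reservoir of its host, as described next.
\item Divide each list and each reservoir into consecutive cells of level $j+1$.
\end{enumerate}

The pool of a node at depth $i$ has one segment for each token of color $i\bmod10$, whose length is the weight of the token. The root uses color $10$ as well. A \emph{spare} segment of length in $[Q,2Q)$ makes the total a multiple of $Q$.

The tokens travel down the component. Each internal node takes the tokens it holds that were created fewer than ten generations above it, including its own, and sends half of each color to each child. Their number is in the range of Lemma~\ref{lem:tokens}. A token that has descended ten generations goes to the port of the node it has reached. For some $y\in Y$, the first $y$ places of the spare segment go to the port of the left child, and the rest go to the port of the right child. Every segment is filled with consecutive cells taken at the leaf it reaches, pool by pool in a fixed order.

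We need all list lengths to be divisible by $Q$ before item 5. Treat components and sources from right to left. At a source, choose the bundle size so as to correct the gap that receives it. In a component, each leaf other than the root's left child has a prescribed residue to give up. Work downwards, using Lemma~\ref{lem:tokens} to send the right total into one child's subtree, namely the right child at the root and the left child elsewhere. Pools have size divisible by $Q$, so below the root the other child is correct too. This corrects every gap but the first, which is correct because $N$ is a power of $Q$.

\paragraph{Block boundaries.}
When gaps merge, concatenate their lists. Suppose that $M$ stops being major.

If $M$ contains new cores, then it is a trimmed subtree or a leg on a left walk. Its reservoir is \emph{handed over} to the largest new core inside it, which has size at least $|M|/100$. A core receives $O(1)$ reservoirs. It concatenates them with its own, in order of decreasing size of their intervals.

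Otherwise $M$ is a \emph{holder}. Its reservoir is inserted into the list as a contiguous \emph{hole} inside $M$, at a place chosen below. By P2 and the choice of $c$, the reservoir of any major interval $M$ ends up in a holder of size at least $|M|/Q$.

\paragraph{Pointers.}
A position has a \emph{pointer} between two cells of the list of its gap. The pointer stays in place when cells are removed or inserted, and in item 5 its index is divided by $Q$ and rounded down. A pointer at a cut lies after the intervals that end there, and before those that start there.

\begin{lemma}\label{lem:index}
The steps can be carried out, wherever the holes are placed. Before step $j$, each reservoir has $O(\ell^2)$ cells. In a gap $[a,a')$, the pointer of $p$ has index $(p-a)/Q^j+O(\ell^4)$, and the list has $(a'-a)/Q^j+O(\ell^4)$ cells.
\end{lemma}

\begin{proof}
Use induction on $j$. Consider the cells between $a$ and the pointer, locating each reservoir at the start of its interval. In step $i<j$, cells enter or leave this set only across $a$, across the pointer, or through a major interval that contains $p$ and starts after $a$. By P3 and P6 there are $O(\ell+(j-i)\log Q)$ such intervals. Each of these ways accounts for $O(\ell^2Q)$ cells of level $i$, including rounding, holes and handovers. Multiplying by $Q^{i-j}$ and summing over $i$ gives $O(\ell^4)$. The same argument applies to the whole list.

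So a link has at most $2\ell^2Q$ cells, which gives the next bound on reservoirs. A terminal gap of length at least $\ell^2Q^{j+1}$ can supply the $O(\ell Q)$ cells asked of it. A shorter terminal gap with a tap follows a shielded core, by P5. It receives at least $\ell Q$ cells and gives up $O(Q\log Q)$.
\end{proof}

\paragraph{Placing the holes.}
None of the lengths or choices above depends on where the holes are. We may therefore place the holes while assigning addresses top-down. By Lemma~\ref{lem:index}, the index of a list cell of level $j$ determines a position on the line, which varies by $O(\ell^4Q^j)$ on passing to its descendants in the lists.

For a holder $H$, put $k=\lfloor\log_Q|H|\rfloor-4$. Choose a list cell $Z_H$ of level $k$ positioned inside $H$, at distance at least $|H|/C$ from the ends of $H$ and from the holes of the holders containing $H$. Let the hole of $H$ occupy the first addresses below $Z_H$.

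For a large constant $C$ this choice is possible. Sizes at least double along nested holders. So the separation already arranged leaves only $\log C+O(1)$ earlier holes within distance $|H|$ of $H$. For the same reason, $I(v)$ contains $O(1)$ holes of holders that contain $I(v)$.

\subsection{The labels and the decoder}

The label of $v$ describes $A(v)$, and the decoder applies~\eqref{eq:contain}. Fix $v$. Let $I(v)=[p,q)$, let $P$ be the smallest leg containing $v$, and put $K_0=\lceil\log_Q|P|\rceil+1$. The following pointers are \emph{in use}.
\begin{itemize}
\item The pointer of $p$, at all levels.
\item A pointer at $q$, up to level $K_0$. It is created when $q$ is no longer the right end of a major interval starting before $p$. Until then that cut delimits $I(v)$.
\item If one of these touches a source of a remote leg $J$, the pointer of the right end $e$ of that core. It is used from that level to level $\lceil\log_Q|J|\rceil+1$.
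\end{itemize}
Here a pointer \emph{touches} at level $j$ if it lies in a link, or within distance $Q^{j+8}$ of a tap of its gap. It then \emph{sees} the reservoirs that receive cells from that tap, from that link, or across that link. Within a block it sees $O(1)$ reservoirs. Indeed, the child relation on gaps is fixed within a block, and these reservoirs are a bounded number of steps from the pointer's gap, or from the top of the chain of right children leading to it.

The \emph{view} of a pointer gives the addresses of the list cells within $R=\ell^5$ places of it. Entries beyond the ends of the list are arbitrary. Thus splitting a list or deleting a bundle from its front requires no information.

The decoder works downwards through the levels. It maintains the views of the pointers in use. At levels $j\le K_0$ it also maintains the set $A_j$ of addresses of the cells located in $I(v)$, in lists or in reservoirs of intervals inside $I(v)$. The set $A_{K_0}$ is a segment of the view of $p$, and $A_0=A(v)$. At the last level of their use, the other pointers are within $O(\ell^4)$ places of $p$, so they are initialized from its view.

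The reservoir of $M$ always occupies consecutive addresses. At level $j$ they start at $z_M/Q^j$, for an integer $z_M$ independent of $j$.

\begin{lemma}\label{lem:name}
Suppose that a pointer in use sees the reservoir of $M$ at level $j$, or that $M\supseteq I(v)$ stops being major at a level $j\le K_0$. Then $O(\log Q)$ bits specify $z_M$, given the descriptions of the levels spanning the $4\ell$ bits above $j$.
\end{lemma}

\begin{proof}
We have $|M|\le L^3Q^j$. In the second case this is P6. In the first, the padding of a larger $M$ would make all gaps next to its ends terminal, and keep the pointer away from their taps.

Let $H$ be the final holder of the reservoir, and let $k$ be the level of $Z_H$. After its first handover, a reservoir is part of one that comes first in every later concatenation. So $z_M$ is determined by the address of $Z_H$ and $O(\log\ell)$ more bits.

By the choice of hosts and ports, the pointer is within distance $O(|M|)\le Q^{k+7}$ of $H$, and every cut between them belongs to an interval of size at most $|M|$. By P4 they are in the same gap at level $k$. Follow the ancestors of $Z_H$. Either the one at level $k+7$ is in the view, or an earlier one is moved at a level where the pointer touches. In that case it goes into a reservoir or a bundle whose addresses are part of the description of that level. Either way, $O(1)$ digits in base $Q$ identify $Z_H$. If the pointer is no longer in use at these levels, use $p$ instead.
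\end{proof}

The second case of the lemma is needed only for the $O(1)$ reservoirs that enter $I(v)$ from outside, as holes or by handover. The decoder deletes them from $A_j$.

\begin{lemma}\label{lem:cost}
Given $z_M$ for the reservoirs seen, passing from level $j+1$ to level $j$ costs the following for each pointer in use, plus $O(\log\ell)$ bits if its view at level $j+1$ contains a hole.
\begin{enumerate}
\item If the pointer does not touch, the cost is $\log Q$. Otherwise it is $O(\log Q)$.
\item If it touches a component, then at all but $O(1)$ levels of a block the cost is at most $1.601\log Q$. This improves to $1.004\log Q$ at the right end of a terminal gap, and to $\log Q$ for the pointer of $p$ when $j\ge K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Delete the holes, and replace every known cell by its $Q$ members. If a pointer does not touch, its index modulo $Q$ gives its new view and undoes the rounding.

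The interval $I(v)$ is nested with or disjoint from every major interval. So a component or source that no pointer in use touches acts entirely inside or entirely outside $I(v)$, and needs no description. For a touching pointer it suffices to describe the cells taken at its tap, or the segments sent through its link. These come from $O(1)$ pools and fillers. A bundle is described in the expanded view of $e$. When the pointer's own link is emptied, its new view is a segment of a reservoir. This proves the first claim.

For the second, omit the levels at which the tap is at distance between $Q^j$ and $Q^{j+8}$. Omit also those at which a nonempty link is emptied, if it is the pointer's own link or affects one of these fillers. There are $O(1)$ such levels in a block. At the other levels, the pointer's offset from the tap, the fillers and the places of the pools take $O(\log\ell)$ bits, by Lemma~\ref{lem:index}.

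Let $h$ be the binary entropy function. The tokens from the pool $a$ generations above form a $2^{-a}$ fraction of their color, and cost at most $mh(2^{-a})$ bits. The root's extra color is covered by the missing older pools, since $h(x)\le\sum_{a\ge1}h(2^{-a}x)$ by concavity. At most one further set of tokens passes on its way to a port, and there are at most two parts of spare segments. Now
\[
\sum_{a\ge1}h(2^{-a})\le2+0.5+0.3113+0.1686+\tfrac18\log e<3.161 .
\]
So the total is at most $3.161m+2mh(2^{-10})+2\log|Y|<1.6\log Q$.

At a right end only the root's pool is involved, and it costs $2m+\log|Y|$ bits. When $j\ge K_0$ we need only the view of $p$. Tokens have at least $Q$ cells, so only one token of each pool can appear in it.
\end{proof}

Digits are packed together, so there is no rounding loss per level. Call a non-touching level \emph{cheap} for a pointer if its index is within $2R$ of a multiple of $Q$. Its digit then costs $O(\log\ell)$ bits. A level at which the view contains a hole is touching or cheap, and in the cheap case the saving pays for the hole. By P6, holes appear in views only from $4\ell$ bits below $K_0$ upwards, and we flag cheap levels only in that range.

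Let $K$ be the first level at least $10\ell$ bits above $K_0$ such that no pointer touches in the preceding $10\ell$ bits, and the view of $p$ consists of consecutive addresses. If there is none, let $K$ be the top level. The label contains:
\begin{itemize}
\item $K_0$, $K-K_0$, and the view of $p$ at level $K$;
\item the touching blocks and the flagged levels, listed by successive differences starting from $K_0$;
\item the data of Lemmas~\ref{lem:name} and~\ref{lem:cost} for the levels below $K$.
\end{itemize}
Write its length as $\log N+\ell+E$. Thus $E$ counts everything beyond $K_0$ and one digit per level. It remains to bound $E$.

Let $J$ be a remote leg containing $v$, and let $i$ be its first stage in which $v$ lies in no core. Put
\[
\sigma=(b_i-b_0)\log G,\qquad a=\log(|J|/G^{b_i}).
\]
The blocks from $b_{i-1}$ (or $b_0$, if $i=0$) up to that of level $\lceil\log_Q|J|\rceil+1$ are \emph{irregular}. Blocks that are irregular for no such $J$ are \emph{regular}.

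\begin{lemma}\label{lem:irregular}
In a regular block, $p$ touches neither a source nor the start of a core. The irregular blocks of $J$ contribute at most $a+0.61s+O(\eps\sigma+\log G)$ to $E$, where $s$ is the span of those in which a pointer touches an end of a major sibling of $J$.
\end{lemma}

\begin{proof}
Cores of a remote leg that does not contain $v$ cannot be touched, by P1. If $p$ or $q$ touches a source or the start of a core of $J$, then $v$ is left out by the next trimming at the latest. This gives the first claim.

The blocks from $b_{i-1}$ to $b_{i+1}+3$ span $O(\eps\sigma+\log G)$ bits. For these, and for the last two irregular blocks, use the bound $O(\log Q)$ per level.

In the remaining blocks at most two views are needed. Indeed, if $e$ is in use, then either $v$ is on the heavy path through the source and $e=q$, or $|P|\le T_i$ and $q$ is no longer in use. If sources of both stages $i-1$ and $i$ were touched, then no fork separates them, and they have the same $e$.

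None of $p,q,e$ is interior to a core of stage $i$. By P1 they touch nothing inside $J$ in later stages. Padding keeps them away from the ends of the parent of $J$. So they can touch only at ends of major siblings of $J$. If neither pointer touches, a level costs $2\log Q$. Otherwise, apart from $O(\log Q)$ bits per block, it costs at most $(1.601+1.004)\log Q$, because a tap touched by both is described once.
\end{proof}

\begin{lemma}\label{lem:excess}
$E\le\gamma\ell+O(\log G)$.
\end{lemma}

\begin{proof}
Identify level $j$ with the interval $[j\log Q,(j+1)\log Q]$.

\emph{Dips.} Suppose that $p$ touches in a regular block $b$. The end of its gap concerned is an end of a major leg $M$ whose parent contains $v$. Its distance $D$ from $p$ satisfies $\pi(M)\le D<G^{b+2}$. As $|M|\ge G^{b+3}$, we have $\omega(M)<L$, and we get a dip. It contains block $b+2$, and all but $O(1)$ of the levels of block $b$ at which $p$ touches that end. Each block gives at most two dips. If $M$ is remote, then~\eqref{eq:b0} and $\pi(M)<G^{b+3}$ give
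\begin{equation}\label{eq:free}
G^{b+3}\le|M|/d_M^{\varphi}.
\end{equation}
We can always arrange the last hypothesis of Lemma~\ref{lem:dips}. If a smaller leg $M$ is not in the parent of $M'$, then this parent has an end between $v$ and $M$. Replacing $M$ by it only enlarges the dip.

\emph{High levels.} Divide the levels from $K_0$ upwards into windows spanning $\ell^3$ bits. Any $r$ dips obtained as above cover at least $r/2$ blocks. By Lemma~\ref{lem:dips} and P3, a window therefore has $O(\ell/\log G)$ regular touching blocks. It meets the irregular blocks of at most one leg, and these span $O(\ell)$ bits. So each window adds $O(\ell)$ to $E$.

At a non-touching level, the addresses in a view can fail to be consecutive only at an index divisible by $Q$. By the choice of $K$, a complete window below $K$ is thus cheap, except for levels spanning $O(\ell^2)$ bits. Its savings pay for the next window. Hence we may ignore all levels above the first window.

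\emph{Charging.} At most one remote leg $J$ has irregular blocks among the remaining levels. Suppose first that $J$ exists and that $\omega(J)<L$. Take the dips of the remaining regular blocks, and add up to two more.

The first belongs to $J$. By P2, $v$ is within $10T_i$ nodes of an anchor of rank $i+1$. Use $D=\min\{10T_i,|J|\}$, which is at least $\pi(J)$. This dip has length $\rho_J\ge a-O(\eps\sigma+\log G)$.

The second belongs to the largest sibling $M$ touched in Lemma~\ref{lem:irregular}. Each touched sibling has at most $L^4|J|$ nodes, so its value of $d$ is at least $d_J/2$. Comparing~\eqref{eq:b0} for $J$ with the rule that makes these siblings major gives $s\le\max\{0,\log(|M|/|J|)\}+O(\log G)$. Unless $s=O(\log G)$, we may use $D=Q^{11}|J|$. This gives a dip above $\log|J|$, of length at least $s-O(\log G)$.

Let $r$ be the number of dips, and let $\rho_J+\rho'$ be the measure of their union. We charge costs to the part of the union outside the dip of $J$.
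\begin{itemize}
\item A regular touching block $b$ has overhead $O(\log Q)$. This covers its reservoirs, its exceptional levels, and $O(\log\ell)$ bits for listing it and for each of its dips. Charge it to block $b+2$, at rate $0.005$.
\item Its other touching levels cost at most $0.601\log Q$ extra each below $K_0$, and nothing extra from $K_0$ on. Charge each to itself.
\item Charge $0.61s$ to the dip of the sibling.
\item A listed difference spanning $x\ge\ell^5$ bits costs $\log x$ more. It leads down to a regular block $b$, whose leg $M$ is a child of $P$ with $d_M\ge x/2$. By~\eqref{eq:free}, the dip of $M$ contains at least $\varphi\log(x/2)$ bits above block $b+2$, to which nothing else is charged. Charge them at rate $\gamma$.
\end{itemize}
The total rate is nowhere above $\gamma$. Outside the irregular blocks, $q$ is in use for only $O(1)$ blocks. Hence, with any fixed constant in the term on the left,
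\begin{equation}\label{eq:charge}
E+O(r\log\ell)\le\gamma\rho'+a+O(\eps\sigma+\log G).
\end{equation}

By~\eqref{eq:b0}, $a+\sigma\le\varphi\log d_J+3\log G$. Therefore
\[
a=\gamma a+\gamma^2a\le\gamma\rho_J+\gamma\log d_J-\gamma^2\sigma+O(\eps\sigma+\log G).
\]
A largest leg among our dips is $J$, or a sibling with $d\ge d_J/2$. So Lemma~\ref{lem:dips} gives
\[
\rho'+\rho_J+\log d_J\le\ell+O((r+i)\log\ell).
\]
Also $i\log\ell\le\eps\sigma$. Substituting in~\eqref{eq:charge} gives $E\le\gamma\ell-\gamma^2\sigma+O(\eps\sigma+\log G)$, which suffices for small $\eps$.

If $\omega(J)=L$, then $a+\sigma=O(\log G)$ by~\eqref{eq:b0}, so the irregular blocks cost $O(\log G)$. In this case, and when $J$ does not exist, the same charging works with the dips of the regular blocks alone.
\end{proof}

Since $\log N=\log n+O(\log Q)$ and $G=\ell^{O(1)}$, we have proved the upper bound.

\begin{theorem}\label{th:upper}
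There is an ancestry-labeling scheme for $n$-node forests with labels of at most $\log n+\varphi\log\log n+O(\log\log\log n)$ bits. Each label describes a set, and the decoder tests containment.
\end{theorem}

\section{The lower bound}\label{sec:lower}

\subsection{Informal description}

Hang subtrees of random sizes at random places along a path. If the labels available for the path form essentially one chain, then the labels at the tops of the subtrees must specify both ends of an interval. Otherwise the path needs additional labels at this scale. Repeating this over many scales produces a path that needs many labels per node. We then use such paths in place of ordinary ones, and repeat. The exponents evolve as in Euclid's algorithm, which is how $\varphi$ appears.

\subsection{The random trees}

Fix a decoder, and let $\mathcal D(x)$ be the set of labels that it declares descendants of $x$. Each of our trees has a \emph{spine}, which is a path from the root to a node called the \emph{tail}. For sets of labels $X\subseteq V$, a tree \emph{embeds in} $(V,X)$ if it has a correct labeling from $V$ in which the spine is labeled from $X$.

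Choose constants $q\ll C\ll k_0$, and then a small $c_0>0$. The construction has phases $k=k_0,2k_0,4k_0,\dots$ In phase $k$, put $\sigma=\log^Ck$, $z=\log^2k$, $B=c_0k^\gamma/\sigma^4$, and
\[
D_i=\sigma(k/\sigma)^{\varphi^{-2i}},\qquad A_i=q(k/\sigma)^{\varphi^{1-2i}},\qquad\lambda_i=\max\{1,A_i/\sigma\}.
\]
Let $r\le\log\log k$ be the least index with $\lambda_r=1$. Put $G_i=q^{2(r-i)}$, $S_i=G_iD_i$ and $K=\lceil kG_0z^2\rceil$. Note that $G_0\le(\log k)^{2\log q}$. For $1\le i\le r$ we have
\begin{equation}\label{eq:params}
A_iD_i=qD_{i-1},\quad \frac{\lambda_iD_{i-1}}{\lambda_{i-1}}\ge\sigma,\quad A_i\ge\max\{\lambda_i,\sigma^{1/3}\},\quad D_i\ge\sigma,\quad S_i\le k .
\end{equation}

A phase has a counter $\kappa$, which runs from $k$ to $8k$. At each moment we have a nominal size $w$, and random trees $Z_0,\dots,Z_r$ of \emph{types} $0,\dots,r$. Put $u=Bw$. Given $(V,X)$, let $p$ be the probability that $Z_i$ embeds in it, and let $\Delta=\ln(1/p)/z$. We maintain the following for all $i$ and all $(V,X)$:
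\begin{align}
|V|/u+\Delta&\ge\kappa-qD_i,\label{eq:a}\\
(|V|+(\lambda_i-1)|X|)/u+\Delta&\ge\kappa+S_i.\label{eq:b}
\end{align}

The tree $Z_0$ is always a spine of $w$ nodes, with a copy of $Z_r$ below its tail. Its inequalities follow from~\eqref{eq:b} for type $r$, because $(\lambda_0-1)/B\ge S_0$.

At the start of a phase, each of $Z_1,\dots,Z_r$ is the last $Z_r$ of the previous phase. As $B$ at most doubles, this tree satisfies $|V|/u+\Delta\ge2k$, which is enough. The first phase starts with a path of $w=k_0$ nodes, and the same inequality holds for small $c_0$.

A step increases $\kappa$ by one and multiplies $w$ by $K$. Each new tree is built from a \emph{skeleton} with $K$ nodes, called \emph{slots}. Each slot is replaced by a \emph{tag}, which is a path of $\lceil w/k\rceil$ nodes, followed by an independent copy of an old tree. Child slots hang from the tail of this copy.

For type $i\ge1$, put $A=\lceil A_i\rceil$, $H=\lceil A_iD_i\rceil$ and $M=\lfloor K/4H\rfloor$. Number the slots $1,\dots,K$. For each $0\le x<M$, independently choose $s$ uniformly in $4Hx+(H,2H]$ and $a$ uniformly in $[A,2A)$, and put $t=s+a+1$.

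The slots strictly between $s$ and $t$ form a \emph{branch}. Its \emph{head} $t-1$ is a child of $t$, and its other slots are leaves below the head. The slots outside all branches form the \emph{main path}, with numbers increasing towards the root. Their tags and spines form the new spine. The slots $s$, $t-1$ and $t$ have type $i-1$, the leaves of branches have type $r$, and all other slots have type $i$.

There are $O(K/k)$ slots of type $0$. So each step adds $O(1/k)$ to the ratio of actual to nominal size, and all trees have $O(w\log k)$ nodes. Also $\log w=O(k\log k)$.

\subsection{The induction step}

Consider a random skeleton with $K$ slots, where we allow any $k\le K\le k^3$. Let $p>0$ and $\Delta$ refer to the resulting tree and a pair $(V,X)$. Let $\nu$ be a measure on $V$.

Given disjoint sets $V_b$, one for each slot, we define two errors of a label $x\in V_b$. Its \emph{spine error} is the measure of the labels in the sets $V_{b'}$, $b'\ne b$, for which membership in $\mathcal D(x)$ disagrees with ``$b'$ is below $b$''. Its \emph{off-spine error} is the measure of the labels in those sets that belong to $\mathcal D(x)$.

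\begin{lemma}\label{lem:cert}
Let $|V|\le k^5w$ and $\tau>0$. With probability at least $p/4$ the skeleton is \emph{good}, in the following sense. There are disjoint sets $V_b\subseteq V$, and sets $X_b\subseteq V_b$ with $X_b\subseteq X$ on the main path, such that the values $\Delta_b$ of the slots for the pairs $(V_b,X_b)$ satisfy
\[
\sum_b\Delta_b\le\Delta+K .
\]
Moreover, either $\nu(V\setminus\bigcup V_b)>\tau$, or every label of $X_b$ has spine error at most $\tau$ and every label of $V_b\setminus X_b$ has off-spine error at most $\tau$.
\end{lemma}

\begin{proof}
Fix an embedding for each outcome that has one. Sample labels at rate $O(k\log K/w)$. By averaging, some set of $k^{O(1)}$ labels meets every tag, in outcomes of total probability at least $p/2$. With probability at least $p/4$, the skeleton gives these outcomes conditional probability at least $p/4$. Fix such a skeleton.

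For each of these outcomes, record one sampled label from each tag. Let $V_b$ consist of the labels that are descendants of exactly the recorded labels of $b$ and of the slots above $b$. Let $X_b$ be $V_b\cap X$ on the main path, and $V_b$ elsewhere.

Suppose that the copy in some slot uses a label whose error, in the role in which it is used, exceeds $\tau$. Then record this label, its slot and its role, and delete from the other slots' sets the labels counted by the error. If there is no such label, restrict $X_b$ to the labels of spine error at most $\tau$. Then restrict $V_b$ to $X_b$ and the labels of off-spine error at most $\tau$.

In both cases each copy embeds in $(V_b,X_b)$, and these sets depend only on the record. There are $e^{O(K\log k)}$ records, since $\log|V|=O(k\log k)$. By independence, one of them has $\prod_be^{-z\Delta_b}\ge p\,e^{-O(K\log k)}$.
\end{proof}

\begin{lemma}
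A step preserves~\eqref{eq:a} and~\eqref{eq:b}.
\end{lemma}

\begin{proof}
Fix $i\ge1$, and let $w,u,\kappa$ have their old values. If either new inequality fails, then $p>0$ and $|V|\le k^5w$, so Lemma~\ref{lem:cert} applies.

For~\eqref{eq:a}, sum the old inequalities over the slots, using~\eqref{eq:b} for the leaves of branches and~\eqref{eq:a} for the rest. This gives
\[
|V|/u+\Delta+K\ge K(\kappa-qD_i)+qD_iM(A-1)-3MH\ge K(\kappa-qD_i+q/10-1).
\]
Dividing by $K$ proves the new~\eqref{eq:a}.

Now suppose that the new~\eqref{eq:b} fails. Put $\nu(Y)=(|Y|+(\lambda_i-1)|Y\cap X|)/u$ and $\kappa'=\kappa+S_i$. Then $\nu(V)+K\Delta<K(\kappa'+1)$.

\emph{All inequalities are nearly tight.} For a good skeleton, each slot has $\delta_b:=\nu(V_b)+\Delta_b-\kappa_b\ge0$. Here $\kappa_b$ is $\kappa$ for the leaves of branches, $\kappa-H$ for the slots of type $i-1$, and $\kappa'$ for the rest. We have $\sum_b(\kappa'-\kappa_b)=O(KG_i)$. Call $V\setminus\bigcup V_b$ the \emph{waste}. Then
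\[
\nu(\text{waste})+\sum_b\delta_b+(K-1)\Delta\le\eta
\]
for some $\eta=\Theta(KG_i)$ that does not depend on $\tau$. Take $\tau=\eta$, so that the second alternative of Lemma~\ref{lem:cert} holds. It also follows that $\Delta=O(G_i)$ and $\sum_b|\nu(V_b)-\kappa'|=O(\eta)$.

Write $Y\approx Y'$ if $\nu(Y\triangle Y')=O(\eta)$. For $x\in X_b$ we have $\mathcal D(x)\approx\bigcup_{b'\text{ below }b}V_{b'}$. For every other label outside the waste we have $\mathcal D(x)\approx\emptyset$. Put $P=\eta/\kappa'=O(G_0^2z^2)$. For large $C$ we have $P^2G_0=o(\sigma^{1/3})$.

\emph{Most branches use many labels.} Put $f=S_{i-1}/2\lambda_{i-1}$. By~\eqref{eq:params}, $Af\ge\lambda_if\ge\sigma$. If a slot of type $i-1$ has $|X_b|<fu$, then the old~\eqref{eq:b} gives $\delta_b\ge S_{i-1}/2\ge qG_iH/4$. There are only $O(M/q)$ such slots. So at least half of the branches are \emph{full}, meaning that all three slots $s$, $t-1$ and $t$ have $|X_b|\ge fu$.

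\emph{Few pairs $(s,t)$ can be full.} Fix one good skeleton as a reference. Let $F$ be its waste, and let $\Pi_t$ be the union of its sets $V_1,\dots,V_t$. Call an index $s$ \emph{crowded} if at least $fu$ labels $x\in X\cap F$ have $\nu(\mathcal D(x))=\kappa's\pm O(\eta)$. Since $|X\cap F|\le\eta u/\lambda_i$, there are $O(P\eta/\lambda_if)=o(K)$ crowded indices.

Take a full branch $(s,t)$ of any good skeleton, with neither $s$ nor $t$ crowded. Some label $x\in X_s$ lies outside $F$. In the reference, $\mathcal D(x)$ is then close to the empty set, to a branch, or to a set $\Pi_{s'}$. Since $s\ge H\gg A\gg P$, its measure forces the last case, with $s'=s\pm O(P)$. Thus $V_1\cup\dots\cup V_s\approx\Pi_s$, and the same holds for $t$. So at least $fu$ labels, those of $X_{t-1}$, satisfy
\[
\mathcal D(x)\approx\Pi_t\setminus\Pi_s .
\]
A given label satisfies this relation for $O(P^2)$ pairs. Hence the labels of $X_{t-1}$ can all lie in $F$ for only $O(P^2\eta/f)=o(KA)$ pairs. If one lies outside $F$, then $(s,t)$ is within $O(P)$ of a branch of the reference, which allows $O(MP^2)=o(KA)$ pairs.

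All full branches of good skeletons therefore lie in one fixed set of $o(KA)$ pairs, out of $MHA=\Theta(KA)$. Let $N$ count the branches of a random skeleton that lie in this set. By independence, $\mathbb E\,2^N\le e^{o(M)}$, so $\Pr[N\ge M/2]\le e^{-M/4}$. But the skeleton is good with probability at least $p/4=e^{-O(G_iz)}$, while $M=\Omega(G_0z^2/q)$. This is a contradiction.
\end{proof}

\begin{theorem}\label{th:lower}
Every ancestry-labeling scheme for $n$-node trees uses at least $n\log^\varphi n/(\log\log n)^{O(1)}$ distinct labels. Its label size is therefore at least $\log n+\varphi\log\log n-O(\log\log\log n)$.
\end{theorem}

\begin{proof}
Let $C'$ be a large constant, and put $K'=\lfloor n/(C'w\log k)\rfloor$. Each step multiplies $w$ by $k^{1+o(1)}$, so at some moment $k\le K'\le k^3$. At that moment $k=\Omega(\log n/\log\log n)$.

Hang $K'$ slots of type $r$ from a root, and add leaves to reach $n$ nodes. Let $V=X$ be the set of all labels of the scheme, so that $p=1$. Either $|V|>k^5w$, or Lemma~\ref{lem:cert} and~\eqref{eq:b} give $|V|/u\ge K'(k-1)$. In both cases
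\[
|V|\ge K'(k-1)Bw\ge nk^{\varphi}/(\log k)^{O(1)}.\qedhere
\]
\end{proof}

\section{Small universal posets}\label{sec:posets}

A poset has \emph{tree-dimension} at most $k$ if it is the intersection of the ancestry orders of $k$ forests. A poset is \emph{universal} for a family if it contains each member as an induced suborder.

The sets described by the labels of Theorem~\ref{th:upper}, ordered by containment, form a universal poset for $n$-node forests. As in~\cite{FK}, its $k$-th power is universal for tree-dimension $k$. Conversely, the elements of a universal poset for forests can serve as labels, so Theorem~\ref{th:lower} applies to it.

\begin{theorem}
The $n$-element posets of tree-dimension at most $k$ have a universal poset of size $n^k(\log n)^{\varphi k}(\log\log n)^{O(k)}$. For $k=1$ this is optimal up to a factor $(\log\log n)^{O(1)}$.
\end{theorem}

\section{Further work}\label{sec:further}

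We have not determined the sign or the coefficient of the $\log\log\log n$ term. We also leave open whether the bound of Theorem~\ref{th:upper} can be met with constant query time and linear construction time. Finally, we do not claim that the coefficient $\frac32$ in Theorem~\ref{th:average} is optimal. It is natural to ask how far tokens can lower the average label size.

\end{document}
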